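\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[letterpaper,textwidth=5.9in]{geometry}
\usepackage{hyperref}

\newcommand{\ZZ}{\mathbf Z}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\RR}{\mathbf R}
\newcommand{\PP}{\mathbf P}
\newcommand{\GG}{\mathbf G}
\newcommand{\A}{\mathbf A}
\newcommand{\B}{\mathbf B}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\LL}{\mathcal L}
\newcommand{\N}{\mathcal N}
\newcommand{\OO}{\mathcal O}
\newcommand{\Pol}{\mathcal P}
\newcommand{\FT}{\mathfrak F}
\newcommand{\pH}{{}^p\mathcal H}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\dimtot}{dimtot}

\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem*{lemma*}{Lemma}
\newtheorem*{proposition*}{Proposition}
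\theoremstyle{definition}
\newtheorem*{definition*}{Definition}

\title{Stationary phase for $\ell$-adic sheaves in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We describe the singular support and characteristic cycle of the Fourier
transform of an arbitrary constructible $\ell$-adic sheaf on affine space in
characteristic $p$. To a sheaf we attach a family of cycles on the cotangent
bundle, indexed by real weights. The family takes finitely many values,
related by torus degenerations; its value at weight zero is Saito's
characteristic cycle; and the Fourier transform reflects it.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}
Laumon's principle of stationary phase \cite{La} expresses the ramification of
the Fourier transform of a sheaf on the affine line through that of the sheaf.
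Fu \cite{Fu} and Abbes--Saito \cite{AS10} later identified it in many cases
with a Legendre transform. In several variables, ramification is measured by
Beilinson's singular support \cite{Be} and Saito's characteristic cycle
\cite{Sa}. These were extended to $\ell$-adic coefficients by Barrett
\cite{Ba} and Umezaki--Yang--Zhao \cite{UYZ}, and recently recovered from
microlocalization by Saito--Xiong--Yang \cite{SXY}. Their behavior under the
Radon transform is the foundation of the theory. For the Fourier transform, the
best result known to us is the theorem of Zhou \cite{Zh}, modeled on one of
Brylinski and Malgrange \cite{Br}: a \emph{monodromic} sheaf has the same
characteristic cycle as its transform. For other sheaves this fails, and the
first cycle does not even determine the second. (One can write any Fourier
transform as the Radon transform of an auxiliary sheaf in one more variable,
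but this trades one unknown cycle for another.) In this article we supply the
missing invariants and prove the transformation law for all sheaves, in every
dimension and every characteristic $p>0$.

Our model is the theory of holonomic modules over the Weyl algebra. There,
giving $x$ and $\partial$ varying weights produces the slopes of Laurent
\cite{Lau} and the Gr\"obner fan of Assi--Castro-Jim\'enez--Granger
\cite{ACG}. An \'etale sheaf has no good filtration, so we imitate instead the
semiclassical wave front set of analysis. Non-conical supports of this kind
occur in the complex and real settings in the work of Tamarkin \cite{Tam},
D'Agnolo--Kashiwara \cite{DK} and Takeuchi \cite{Tak}, the last two in
connection with stationary phase. Our tools are Hansen and Scholze's theory of
universal local acyclicity \cite{HS} and the Fourier transform on Berkovich
spaces, first studied by Ramero \cite{Ra}.

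\subsection{}\label{sec:notation}
Fix primes $p\ne\ell$. Let $\Lambda$ be a finite field of characteristic
$\ell$ or an algebraic extension of $\QQ_\ell$, with a nontrivial character
$\mathbf F_p\to\Lambda^\times$. A \emph{sheaf} on $X$ is an object of
$D(X):=D^b_c(X,\Lambda)$. Functors are derived and Tate twists are omitted. We
write $\LL(f)$ for the Artin--Schreier sheaf of a function $f$, and
$\F(g(x))$ for $g^*\F$.

Let $V=\A^n$, and let $(x,\xi)$ be the coordinates on $T^*V=\A^{2n}$. For a
polynomial $f$, let $\Gamma_f\subset T^*V$ be the graph of $df$. For an
$n$-cycle $Z$, let $(Z,\Gamma_f)_x$ be the intersection number at
$(x,df(x))$. For $J\subset\{1,\dots,n\}$ and a nonzero scalar $h$, the
\emph{Fourier transform} in the variables $x_i$, $i\in J$, is
\[
\FT_{J,h}\F:=\mathrm{pr}_!\Big(\F\otimes
\LL\big(-\textstyle\sum_{i\in J}\xi_ix_i/h\big)\Big)[|J|],
\]
where $\mathrm{pr}$ forgets these variables. We regard it as a sheaf on $V$
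again. This functor is perverse t-exact \cite{KL,La}. Let $r_J$ be the
automorphism of $T^*V$ which replaces $(x_i,\xi_i)$ by $(\xi_i,-x_i)$ for
$i\in J$. We drop $J$ from the notation when $J=\{1,\dots,n\}$, and $h$ when
$h=1$.

\subsection{}\label{sec:def}
A \emph{valued field} will be an algebraically closed field $K$ of
characteristic $p$, complete for a nontrivial non-archimedean absolute value.
Its valuation ring is $\OO$, its residue field is $k$, and a bar denotes
reduction. An \emph{extension} $K'$ of $K$ is an extension of valued fields,
with valuation ring $\OO'$ and residue field $k'$. The nearby cycles functor is
$\Psi:=i^*j_*:D(V_K)\to D(V_k)$, where $j$ and $i$ are the inclusions of the
two fibers of $V_\OO$.

Fix $h\in K$ with $0<|h|<1$. For $\F\in D(V_K)$, an extension $K'$ and a
polynomial $f\in\OO'[x]$, put
\[
\Psi_f(\F):=\Psi\big(\F_{K'}\otimes\LL(-f/h)\big)\in D(V_{k'}).
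\]
We identify $\xi\in\OO'^n$ with the linear form $\xi\cdot x$.
\begin{definition*}
The \emph{singular support at scale $h$} of $\F$ is the smallest closed subset
$SS_h(\F)\subset T^*V_k$ such that
$\supp\Psi_\xi(\F)\times\{\bar\xi\}\subset SS_h(\F)_{k'}$ for all extensions
$K'$ and all $\xi\in\OO'^n$. A \emph{characteristic cycle at scale $h$} is an
$n$-cycle $CC_h(\F)$ supported on $SS_h(\F)$ such that
\begin{equation}\label{eq:milnor}
\chi\big(\Psi_f(\F)_x\big)=\big(CC_h(\F),\Gamma_{\bar f}\big)_x
\end{equation}
for all $K'$, $f\in\OO'[x]$ and $x\in V(k')$ for which $(x,d\bar f(x))$ is
isolated in, or does not belong to, $\Gamma_{\bar f}\cap SS_h(\F)_{k'}$.
\end{definition*}
These are not conical in general.

\subsection{}\label{sec:weights}
Now let $k$ be any algebraically closed field of characteristic $p$, and let
$K=k((t^\RR))$ be the field of Hahn series. For $\F\in D(V_k)$ and
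$u\in\RR^n$ put
\[
\F_u:=\F_K(t^{-u_1}x_1,\dots,t^{-u_n}x_n),\qquad
SS^u(\F):=SS_t(\F_u),\qquad CC^u(\F):=CC_t(\F_u).
\]
These see $\F$ in the region where $x_i$ has size $|t|^{-u_i}$ and the
frequency $\xi_i$ has size $|t|^{u_i-1}$. A real number $\theta$ also denotes
the weight $(\theta,\dots,\theta)$.

Suppose $u$ is rational with common denominator $N>0$. Let $\lambda\in\GG_m$
act on $T^*V$ by
$(x_i,\xi_i)\mapsto(\lambda^{Nu_i}x_i,\lambda^{N(1-u_i)}\xi_i)$. The
\emph{initial cycle} of a cycle $Z$ is its specialization
$\ini_uZ:=\lim_{\lambda\to0}\lambda Z$. It is invariant under this action.

\subsection{}\label{sec:main}
The main result is the following.
\begin{theorem*}
Let $\F$ be any sheaf on $V_k$.
\begin{enumerate}[label=(\roman*)]
\item For every $u\in\RR^n$, the set $SS^u(\F)$ is empty or of pure dimension
$n$, and $CC^u(\F)$ exists, is unique and has integer coefficients. If $\F$ is
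perverse, $CC^u(\F)$ is effective with support $SS^u(\F)$.
\item At $u=0$ these are the singular support $SS(\F)$ and the characteristic
cycle $CC(\F)$.
\item Let $u^J$ be obtained from $u$ by replacing $u_i$ with $1-u_i$ for
$i\in J$. Then
\[
CC^{u^J}(\FT_J\F)=r_J\,CC^u(\F),\qquad SS^{u^J}(\FT_J\F)=r_J\,SS^u(\F).
\]
In particular $CC(\FT\F)=r\,CC^1(\F)$ and $SS(\FT\F)=r\,SS^1(\F)$.
\item There is a finite arrangement of rational affine hyperplanes in $\RR^n$
such that $SS^u(\F)$ and $CC^u(\F)$ are constant on each of its relatively
open cells. If $u'$ is rational and $u$ lies in the closure of the cell of
$u'$, then
\[
CC^{u'}(\F)=\ini_{u'}CC^u(\F).
\]
\item Let $\theta>0$, let $0\ne x\in V(k)$, and let $[x]\in\PP^n$ be the point
at infinity in the direction of $x$. The germ of $CC^\theta(\F)$ along
$T_x^*V$ depends only on the restriction of $\F$ to the part of the strict
localization $\PP^n_{([x])}$ lying over $V$. For $\theta<0$, the cycle
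$CC^\theta(\F)$ depends only on the restriction of $\F$ to $V_{(0)}$.
\end{enumerate}
\end{theorem*}
Consider the diagonal weights, for $\F$ perverse. Taking $u=u'$ in (iv) shows
that, for rational $\theta$, the cycle $CC^\theta(\F)$ is homogeneous when $x$
has weight $\theta$ and $\xi$ has weight $1-\theta$. Put
$\rho_\lambda(x,\xi):=(\lambda x,\lambda^{-1}\xi)$, and call $\theta$ a
\emph{slope} of $\F$ if $CC^\theta(\F)$ is not $\rho$-invariant. On an open
interval where $CC^\theta(\F)$ is constant it is homogeneous in $x$ and $\xi$
separately. So the slopes are rational and finite in number, $CC^\theta(\F)$
is locally constant away from them, and for small $\varepsilon>0$
\begin{equation}\label{eq:wall}
CC^{\theta+\varepsilon}(\F)=\lim_{\lambda\to0}\rho_\lambda CC^\theta(\F),
\qquad
CC^{\theta-\varepsilon}(\F)=\lim_{\lambda\to\infty}\rho_\lambda CC^\theta(\F).
\end{equation}
As $\theta$ goes from $0$ to $1$, a canonical finite chain of degenerations
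therefore leads from $CC(\F)$ to $r^{-1}CC(\FT\F)$. By (v), the components
that move at a positive slope are local invariants of $\F$ at infinity.

For example, let $n=1$ and $\F=\LL(x^d)[1]$, with $d\geq2$ prime to $p$. The
only slope is $1/d$, where the cycle is the curve $\xi=d\cdot x^{d-1}$. Its
two limits are $[\xi=0]$ and $(d-1)[x=0]$, and indeed $\FT\F$ is lisse of rank
$d-1$. In terms of the break $d=1/\theta$, the reflection
$\theta\mapsto1-\theta$ is Laumon's rule $d\mapsto d/(d-1)$. On the line,
Laumon's theorem also describes the local monodromy representations; ours
concerns cycles only.

\subsection{}\label{sec:valued}
Parts (i) and (iii) come from a statement over any valued field, for sheaves
that need not be defined over the residue field.
\begin{theorem*}
Let $K$ be a valued field, $0<|h|<1$ and $\F\in D(V_K)$.
\begin{enumerate}[label=(\roman*)]
\item The set $SS_h(\F)$ is empty or of pure dimension $n$. The cycle
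$CC_h(\F)$ exists and is unique. It has integer coefficients, is additive in
distinguished triangles and commutes with extension of $K$.
\item One has $SS_h(\F)=\bigcup_iSS_h(\pH^i\F)$. If $\F$ is perverse, then
$CC_h(\F)$ is effective with support $SS_h(\F)$.
\item For $g\in\OO[x]$, tensoring with $\LL(g/h)$ moves $SS_h$ and $CC_h$ by
$(x,\xi)\mapsto(x,\xi+d\bar g(x))$.
\item One has $CC_h(\FT_{J,h}\F)=r_J\,CC_h(\F)$ and
$SS_h(\FT_{J,h}\F)=r_J\,SS_h(\F)$.
\end{enumerate}
\end{theorem*}
Proposition~\ref{sec:dilatation} gives a direct recipe for the finite fibers
of $CC_h(\F)$ over $V$.

\subsection{}\label{sec:cor}
We end with three applications.
\begin{corollary*}
Let $\F$ be a perverse sheaf on $V_k$.
\begin{enumerate}[label=(\roman*)]
\item For a general linear form $\xi$, the generic rank of $\FT\F$ equals
\[
\sum_x\big(CC(\F),\Gamma_\xi\big)_x+
\sum_{\theta}\sum_{x\ne0}\big(CC^\theta(\F),\Gamma_\xi\big)_x,
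\]
where $\theta$ runs over the slopes of $\F$ in $(0,1)$.
\item One has $CC(\FT\F)=r\,CC(\F)$ if and only if $\F$ has no slope in
$[0,1]$.
\item Let $P$ be a polynomial of degree $d\geq2$ with leading form $P_d$, and
suppose $\Gamma_{P_d}\cap SS^{1/d}(\F)\subset\{0\}$. Then
$\FT(\F\otimes\LL(-P))$ is lisse, the groups $H^i_c(V,\F\otimes\LL(-P))$
vanish for $i\ne0$, and
\[
\dim H^0_c(V,\F\otimes\LL(-P))=\big(CC^{1/d}(\F),\Gamma_{P_d}\big)_0.
\]
If $p\nmid d$, the hypothesis holds for general $P_d$.
\end{enumerate}
\end{corollary*}
Part (i) is the analogue of Laumon's rank formula. Part (ii) determines
exactly which perverse sheaves satisfy the conclusion of Zhou's theorem. For
$\F$ monodromic and $\Lambda$ finite one has $\F_\theta\simeq\F_K$ by
\cite[5.1]{Ve}, so there are no slopes at all. For $\F=\Lambda[n]$, part (iii)
is the vanishing theorem, with dimension $(d-1)^n$, behind Deligne's bound for
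exponential sums \cite[8.4]{De}. Here the coefficients may be arbitrarily
singular and arbitrarily wild at infinity.

\section{Nearby cycles}
From here until \S\ref{sec:rational}, $\Lambda$ is finite. We fix $K$ and $h$
as in \S\ref{sec:def}.

\subsection{}\label{sec:HS}
We abbreviate `universally locally acyclic' to ULA, and use the following
results of Hansen and Scholze \cite[Theorems 1.6, 1.7, 1.9, 2.2 \&
Proposition 1.8]{HS}.
\begin{enumerate}[label=(\alph*)]
\item Over a valuation ring of any rank with algebraically closed fraction
field, every sheaf $\G$ on the generic fiber has a unique ULA extension,
namely $j_*\G$.
\item The ULA property can be checked after base change to such rings of rank
one.
\item Sheaves, ULA sheaves and their morphisms over a filtered colimit of base
rings descend to a finite stage.
\item The functor $\Psi$ is perverse t-exact and commutes with extension of
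$K$ and with external products.
\end{enumerate}
If $g\in\OO[x]$, then $\LL(g)$ is lisse on $V_\OO$, so
$\Psi(\G\otimes\LL(g))=\Psi\G\otimes\LL(\bar g)$. By duality, a sheaf on $V_k$
vanishes on an open set if and only if its costalks $i_x^!$ vanish at all
closed points of that set.

\subsection{}\label{sec:tubes}
We denote a sheaf and its inverse image on the Berkovich analytification by
the same letter. Direct images with compact support on analytic spaces
compose, commute with base change, satisfy the projection formula and agree
with the algebraic ones \cite[\S\S5.2, 5.3, 7.1, 7.7]{B93}. Let $\B^n$ be the
open unit polydisc. Then $R\Gamma_c(\B^n,\Lambda)=\Lambda[-2n]$, while a
closed polydisc is compact with cohomology $\Lambda$.

Write $]Y[$ for the inverse image of $Y\subset\PP^n_k$ under reduction, so
that $]0[\,=\B^n$. Extend $\G\in D(V_K)$ by zero to $\PP^n_K$. For
$U\subset\PP^n_k$ open, $]U[$ is compact and
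$R\Gamma(U,\Psi\G)=R\Gamma(]U[,\G)$, compatibly with restriction
\cite[\S\S4--5]{B94}. Comparing $U=\PP^n_k$ with the complement of a point
$x\in V(k)$ gives $i_x^!\Psi\G\simeq R\Gamma_c(]x[,\G)$. We put
\[
I_x(\F,f):=i_x^!\Psi_f(\F)\simeq R\Gamma_c\big(]x[,\F\otimes\LL(-f/h)\big).
\]
If $\Psi_f(\F)$ vanishes on a punctured neighborhood of $x$, this is also its
stalk at $x$.

\subsection{}\label{sec:osc}
Write $|\xi|=\max|\xi_i|$, and let $\Delta$ be the closed polydisc
$|\xi|\leq|h|$.
\begin{lemma*}
\begin{enumerate}[label=(\roman*)]
\item The direct image with compact support of $\LL(\xi\cdot x/h)$ along
$\B^n\times\A^n\to\A^n$, $(x,\xi)\mapsto\xi$, is $\Lambda_\Delta[-2n]$.
\item If $f\in\OO[x]$, $d\bar f(0)=0$ and $|\xi|\geq1$, then
$R\Gamma_c\big(\B^n,\LL((\xi\cdot x+f)/h)\big)=0$.
\end{enumerate}
\end{lemma*}
\begin{proof}
(i) Let $|a|>1$. The covering $z^p-z=ay$ of the disc $|y|<1$ is the disc
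$|z|<|a|^{1/p}$. The two discs have the same cohomology with compact support,
so $R\Gamma_c(\B^1,\LL(ay))=0$. By base change and the K\"unneth formula, the
direct image vanishes off $\Delta$. On $\B^n\times\Delta$ the function
$g=\xi\cdot x/h$ has $|g|<1$, so $z=-\sum_{i\geq0}g^{p^i}$ solves $z^p-z=g$
and trivializes $\LL(g)$.

(ii) Say $|\xi_1|=|\xi|$, and put $y_1=(\xi\cdot x+f-f(0))/\xi_1\in\OO[x]$.
Its derivative in $x_1$ at the origin is a unit. So $(y_1,x_2,\dots,x_n)$ is
an invertible substitution in $\OO[[x]]$, and defines an automorphism of
$\B^n$. In these coordinates the sheaf is $\LL(\xi_1y_1/h)$, and (i) applies.
\end{proof}

\subsection{}\label{sec:superposition}
The next lemma explains why linear forms suffice in the definition of $SS_h$.
\begin{lemma*}
Let $\F\in D(V_K)$, $f\in\OO[x]$ and $x_0\in V(k)$. Suppose
$I_{x_0}(\F,\xi)=0$ for every extension $K'$ and every $\xi\in\OO'^n$ with
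$\bar\xi=d\bar f(x_0)$. Then $I_{x_0}(\F,f)=0$.
\end{lemma*}
\begin{proof}
Translating, and moving a linear form from $f$ into $\F$, we may assume
$x_0=0$ and $d\bar f(0)=0$. We compute in two ways the cohomology with compact
support of
\[
\F(x)\otimes\LL\big((\xi\cdot(y-x)-f(y))/h\big),\qquad
(x,y,\xi)\in\B^n\times\B^n\times\A^n.
\]
Integrating over $\xi$ first restricts to the diagonal $x=y$ and gives
$I_0(\F,f)[-2n]$. Integrating over $(x,y)$ first gives a complex on $\A^n$
whose stalk at $\xi\in K'^n$ is
\[
R\Gamma_c\big(\B^n_{K'},\F\otimes\LL(-\xi\cdot x/h)\big)\otimes
R\Gamma_c\big(\B^n_{K'},\LL((\xi\cdot y-f(y))/h)\big).
\]
The first factor vanishes for $|\xi|<1$ by hypothesis. The second vanishes for
$|\xi|\geq1$ by Lemma~\ref{sec:osc}(ii).
\end{proof}

\section{Universal local acyclicity}
We need two statements on the variation of nearby cycles in families.

\subsection{}\label{sec:spreading}
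The first is a variant of Orgogozo's theorem on modifications \cite{Or}, in
which the modification is finite and flat. Let $A$ be a valuation ring of
characteristic $p$ which is a filtered union of subrings $A_\alpha$. Let
$S\subset A$ be a multiplicative set with $A[S^{-1}]=\Frac A$, and put
$A_\alpha^\circ:=A_\alpha[(S\cap A_\alpha)^{-1}]$.
\begin{lemma*}
Let $\G$ be a sheaf on $V\times\Spec A_\alpha^\circ$. After enlarging
$\alpha$, there are a nonzero finite free $A_\alpha$-algebra $R$ and a ULA
sheaf $\widetilde\G$ on $V_R$ which agrees with $\G$ over
$R\otimes_{A_\alpha}A_\alpha^\circ$.

Let $\OO'$ be the valuation ring of any valued field, $s:A_\alpha\to\OO'$ a
homomorphism, and $b:R\to k'$ an extension of $\bar s$. Then $s$ extends to a
homomorphism $R\to\OO'$ with reduction $b$. If $s$ kills no element of $S$,
then $\Psi(\G_s)\simeq\widetilde\G_b$. In particular, the isomorphism class of
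$\Psi(\G_s)$ depends only on $\bar s$.
\end{lemma*}
\begin{proof}
Let $\Omega$ be an algebraic closure of $\Frac A$, let $\bar A$ be the
integral closure of $A$ in $\Omega$, and let $j:V_\Omega\to V_{\bar A}$. The
local rings of $\bar A$ are valuation rings of $\Omega$. Over each of them
$\G_\Omega$ has a ULA extension by \S\ref{sec:HS}(a), which spreads to a
Zariski neighborhood by (c). On this neighborhood it equals $j_*\G_\Omega$, as
one checks over the local rings using (a). So $j_*\G_\Omega$ is constructible
and ULA. Now $\bar A$ is the union of its finite $A$-subalgebras, and these
are free because they are torsion-free. By (c), the sheaf and its
identification with $\G$ descend to one of them, and then, together with this
algebra, to some $A_\alpha$.

The $\OO'$-algebra $R\otimes_{A_\alpha}\OO'$ is finite and flat. The maximal
ideal defined by $b$ therefore contains a prime lying over $(0)$. The quotient
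by this prime is a domain finite over $\OO'$, hence is $\OO'$. This extends
$s$. The inverse image of $\widetilde\G$ on $V_{\OO'}$ is ULA, so by (a) its
special fiber is $\Psi$ of its generic fiber.
\end{proof}

\subsection{}\label{sec:isolated}
The second statement concerns isolated singularities.
\begin{proposition*}[{\cite[Proposition 6.1]{Or}, \cite[Proposition 2.8]{Sa}}]
Let $g:X\to S$ be a finitely presented map of affine $\mathbf F_p$-schemes.
Let $\G\in D(X)$ be ULA off a constructible closed subset $Z$ quasi-finite
over $S$. For a geometric point $x$ of $X$, let $\N_x$ be the direct image of
$\G$ along $X_{(x)}\to S_{(g(x))}$. Then $\N_x$ is constructible and its
formation commutes with any base change in $S$. For a specialization
$\eta\rightsquigarrow\zeta$ of geometric points of $S_{(g(x))}$ there is a
distinguished triangle
\[
\N_{x,\zeta}\to\N_{x,\eta}\to
\bigoplus_z\Cone(\G_z\to\N_{z,\eta})\to,
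\]
where $z$ runs over the points of $Z\times_XX_{(x)}$ above $\zeta$.
\end{proposition*}
The references assume $S$ noetherian. The general case follows: the data
descend to a noetherian base by \S\ref{sec:HS}(c), and the conclusions there
are compatible with base change.

\section{Singular support}
In this section we prove Theorem~\ref{sec:valued}(i)--(iii), except for
integrality. Until \S\ref{sec:fourier}, cycles have rational coefficients.

\subsection{}\label{sec:tests}
Singular supports in characteristic $p$ need not be Lagrangian, so we need
test functions adapted to an arbitrary subvariety. Let $\Pol$ be the affine
space of polynomials of degree at most $d$, for some $d\geq p+1$. For
$Y\subset T^*V_k$, let $Z_Y\subset V_k\times\Pol_k$ be the inverse image of
$Y$ under $(x,f)\mapsto(x,df(x))$.
\begin{lemma*}
\begin{enumerate}[label=(\roman*)]
\item If $Y$ is closed of dimension at most $n$, there is an $f\in\Pol(k)$
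such that $(x,\xi)\mapsto\xi-df(x)$ is a finite map $Y\to\A^n$. Through every
closed point of $T^*V_k$ passes a graph $\Gamma_f$, $f\in\Pol(k)$, which meets
$Y$ in a finite set.
\item If $C$ is closed and irreducible, then $Z_C$ is irreducible of dimension
$\dim\Pol+\dim C-n$. If $\dim C=n$, it is dominant and generically finite over
$\Pol_k$.
\end{enumerate}
\end{lemma*}
\begin{proof}
(i) For a matrix $a$, put $f=\sum a_{ij}x_ix_j^p$. Then $df(x)=ay$, where
$y_j=x_j^p$. The map $(x,\xi)\mapsto(y,\xi)$ is finite. On the image of $Y$,
the linear projection $(y,\xi)\mapsto\xi-ay$ is finite for general $a$, by
Noether normalization. For the second claim, add a linear form to $f$.

(ii) The map $V\times\Pol\to T^*V$ is a trivial bundle in affine spaces. If
$\dim C=n$, some fiber of $Z_C\to\Pol_k$ is finite and nonempty by (i).
\end{proof}
So an $n$-cycle supported on such a $Y$ is determined by its local
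intersection numbers with the graphs that meet $Y$ in a finite set: test at a
point lying on only one component of $Y$. By (ii), an $n$-cycle $Z$ on
$T^*V_k$ is also determined by the single zero-cycle $Z\cdot\Gamma_f$, where
$f$ is the generic point of $\Pol_k$.

\subsection{}\label{sec:support}
By Lemma~\ref{sec:superposition}, applied over $K'$, we have for every
$f\in\OO'[x]$
\begin{equation}\label{eq:support}
\supp\Psi_f(\F)\subset\{x:(x,d\bar f(x))\in SS_h(\F)_{k'}\}.
\end{equation}
Applying this to $\F$ and to $\F\otimes\LL(g/h)$ proves
Theorem~\ref{sec:valued}(iii) for $SS_h$. The equality
$SS_h(\F)=\bigcup_iSS_h(\pH^i\F)$ follows from the t-exactness of $\Psi$.
\begin{proposition*}
One has $\dim SS_h(\F)\leq n$.
\end{proposition*}
\begin{proof}
The valuation ring of the Gauss norm on $K(\xi_1,\dots,\xi_n)$ is the union of
the rings $A_\alpha=\OO[\xi][1/e]$, where $e\in\OO[\xi]$ and $\bar e\ne0$.
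Apply Lemma~\ref{sec:spreading} to $\G=\F\otimes\LL(-\xi\cdot x/h)$, with $S$
the set of powers of $h$. We obtain $e$, $R$ and $\widetilde\G$. Let
$\xi\in\OO'^n$ satisfy $\bar e(\bar\xi)\ne0$. For any $c\in\OO'^n$, the
vectors $\xi$ and $\xi-hc$ have the same reduction, so
\[
\Psi_\xi(\F)\simeq\Psi_{\xi-hc}(\F)=\Psi_\xi(\F)\otimes\LL(\bar c\cdot x).
\]
This forces $\Psi_\xi(\F)$ to have finite support. Indeed, let $W$ be a
component of its support. The cohomology of the generic stalk along $W$ is a
nonzero Galois module, trivial over some finite extension $E$ of $k'(W)$. By
the displayed isomorphism, $\LL(cx_i)$ is trivial over $E$ for all $c\in k'$.
If $x_i$ were nonconstant on $W$, the equations $z^p-z=cx_i$ would generate an
infinite algebraic extension of $k'(x_i)$ inside the finitely generated field
$E$. This is impossible, so $W$ is a point.

It follows that the locus in $V\times\Spec(R\otimes_\OO k)$ where
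$\widetilde\G$ has nonzero stalk is a constructible set with finite fibers
over the $\xi$-space. The closure $Y$ of its image in $T^*V_k$ has dimension
at most $n$, and Lemma~\ref{sec:spreading} gives
$SS_h(\F)\subset Y\cup\{\bar e(\xi)=0\}$. So, for every $\F$, the components
of $SS_h(\F)$ that dominate the $\xi$-space have dimension at most $n$.

Suppose $C$ is a component of dimension greater than $n$. Apply
Lemma~\ref{sec:tests}(i) to an $n$-dimensional closed subvariety of $C$, and
lift the resulting polynomial to $f\in\OO[x]$. Then $C-d\bar f$ is a component
of $SS_h(\F\otimes\LL(-f/h))$ which dominates the $\xi$-space, a
contradiction.
\end{proof}

\subsection{}\label{sec:cycle}
We construct the cycle by a continuity argument, following the plan of
\cite[\S5]{Sa}.
\begin{proposition*}
There is a unique $n$-cycle $CC_h(\F)$ supported on $SS_h(\F)$ which
satisfies~\eqref{eq:milnor}.
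\end{proposition*}
\begin{proof}
Uniqueness was noted in \S\ref{sec:tests}. It holds already for polynomials of
degree at most $p+1$, so it suffices to prove existence for each $\Pol$
separately.

Let $\G$ be the extension by zero of $\F\otimes\LL(-f(x)/h)$ from
$V\times\Pol_K$ to $V\times\Pol_\OO$. Let $Z=Z_{SS_h(\F)}$, a constructible
closed subset contained in the special fiber. We claim that $\G$ is ULA over
$\Pol_\OO$ off $Z$, and check this using \S\ref{sec:HS}(b). A valuation ring
of rank one over $\Pol_\OO$ may lie over $\Pol_K$, where $\G$ is a lisse twist
of a constant family. It may lie over $\Pol_k$, where $\G=0$. Otherwise it
defines, after completion, a point $f\in\Pol(\OO')$, and the claim is
\eqref{eq:support}.

Let $y=(x,\bar f)$ be a geometric point of $Z$ isolated in its fiber over
$\Pol$. Proposition~\ref{sec:isolated} applies on a neighborhood of $y$. The
strict localization of $\Pol_\OO$ at $\bar f$ is normal, hence irreducible.
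Let $\eta$ be its geometric generic point, and put
$\varphi(y):=\chi(\N_{y,\eta})$. This number depends only on the image of $y$
in $Z$. If $\zeta$ lies over $\Pol_K$, no point of $Z$ lies above it, and the
triangle gives $\N_{y,\zeta}\simeq\N_{y,\eta}$. By base change,
\[
\chi\big(\Psi_f(\F)_x\big)=\varphi(x,\bar f)
\quad\text{for every lift $f\in\Pol(\OO')$ of $\bar f$.}
\]
Now take $\zeta$ over the generic point of $\Pol_k$. Since $\G$ vanishes on
$Z$, the triangle gives
\begin{equation}\label{eq:flat}
\varphi(y)=\sum_z\varphi(z).
\end{equation}
By Proposition~\ref{sec:support} and Lemma~\ref{sec:tests}(ii), each $z$ lies
over the generic point of $Z_C$ for exactly one component $C$ of $SS_h(\F)$,
and this component has dimension $n$.

For each such $C$, the function
$\varphi_C(x,\bar f):=(C,\Gamma_{\bar f})_x$ also satisfies \eqref{eq:flat},
by conservation of intersection numbers \cite[Lemma 2.3]{Sa}. It is positive
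at the generic point of $Z_C$. Let $m_C$ be the value of $\varphi/\varphi_C$
there. Then \eqref{eq:flat} gives $\varphi=\sum m_C\varphi_C$ at every $y$, so
$\sum m_C[C]$ satisfies \eqref{eq:milnor}.
\end{proof}
Additivity, compatibility with extension of $K$, and
Theorem~\ref{sec:valued}(iii) for $CC_h$ follow from \eqref{eq:milnor} and
\S\ref{sec:tests}. So does compatibility with translations by $\OO^n$. The
K\"unneth formula for $\Psi$ gives
$SS_h(\F\boxtimes\F')\subset SS_h(\F)\times SS_h(\F')$. Testing with
polynomials $f(x)+f'(y)$ then gives
\begin{equation}\label{eq:product}
CC_h(\F\boxtimes\F')=CC_h(\F)\times CC_h(\F').
\end{equation}

\subsection{}\label{sec:positive}
It remains to exclude components of dimension less than $n$.
\begin{proposition*}
If $\F$ is perverse, $CC_h(\F)$ is effective with support $SS_h(\F)$.
\end{proposition*}
\begin{proof}
A perverse sheaf with finite support lives in degree zero. So $\varphi\geq0$,
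and the cycle is effective. Let $Y$ be its support. We must show that
$I_x(\F,\xi)=0$ whenever $\xi\in\OO'^n$, $x\in V(k')$ and
$(x,\bar\xi)\notin Y_{k'}$.

Choose $f\in\OO'[x]$ such that $\Gamma_{\bar f}$ passes through $(x,\bar\xi)$
and meets $SS_h(\F)_{k'}$ in a finite set. Let $c$ be a linear form over any
further extension, with $\bar c=0$. Then $\Psi_{f+c}(\F)$ is perverse with
finite support, and its Euler characteristic at $x$ is zero by
\eqref{eq:milnor}. Hence $I_x(\F\otimes\LL(-f/h),c)=0$. Now apply
Lemma~\ref{sec:superposition} to the sheaf $\F\otimes\LL(-f/h)$ and the
polynomial $\xi-f$.
\end{proof}

\section{The Fourier transform}
We compare a sheaf with its transform by testing both against quadratic forms.
We do this for $\F\boxtimes\F$, where split forms suffice. The argument then
works equally well in characteristic $2$, and proves integrality at the same
time.

\subsection{}\label{sec:linear}
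For an $n\times n$ matrix $A$, put $q_A(x,y):=x\cdot Ay$, a function on
$V\times V$. Its graph consists of the points
$((x,Ay),(y,A^{\mathsf T}x))$.
\begin{lemma*}
Let $L\subset T^*V_k$ be a linear subspace of dimension $n$. For general $A$,
one has $\Gamma_{q_A}\cap(L\times L)=0$.
\end{lemma*}
\begin{proof}
The condition is open in $(A,L)$, so it suffices to find one $A$. First
suppose $L=U\times U'$, with $U$ in the $x$-space and $U'$ in the $\xi$-space.
For invertible $A$ the condition is $AU\cap U'=0=A^{\mathsf T}U\cap U'$. Each
equality holds for general $A$, since $\dim U+\dim U'=n$.

In general put $L_\lambda=\{(x,\lambda\xi):(x,\xi)\in L\}$. The limit $L_0$ in
the Grassmannian is stable under scaling $\xi$, so it has the form just
treated. A matrix $A$ which works for $L_0$ works for some $L_\lambda$ with
$\lambda\ne0$. Then $\lambda^{-1}A$ works for $L$.
\end{proof}

\subsection{}\label{sec:packets}
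Assume $J=\{1,\dots,m\}$, and write $x=(x',x'')$ and $y=(y',y'')$ accordingly.
Let $A=(A_{ij})$ be a block matrix over $\OO$ with $A_{11}\in GL_m(\OO)$. Put
$q=q_A$ and
\[
q^\vee(\xi',x'',\eta',y''):=x''\cdot A_{22}y''
-(\eta'-A_{21}^{\mathsf T}x'')\cdot A_{11}^{-1}(\xi'-A_{12}y'').
\]
Expanding both sides, one finds
\begin{equation}\label{eq:square}
q^\vee+\xi'\cdot x'+\eta'\cdot y'=q-a\cdot b,\qquad
a:=\eta'-\partial_{y'}q,\quad b:=A_{11}^{-1}(\xi'-\partial_{x'}q).
\end{equation}
\begin{lemma*}
One has $\Gamma_{\bar q^\vee}=(r_J\times r_J)\Gamma_{\bar q}$. If $\G$ is a
sheaf on $(V\times V)_K$ and $\G^\vee$ is its Fourier transform in $(x',y')$
with parameter $h$, then $I_0(\G^\vee,q^\vee)\simeq I_0(\G,q)$.
\end{lemma*}
\begin{proof}
Differentiate \eqref{eq:square} at a point where $a=b=0$. This gives
$\partial_{\xi'}q^\vee=-x'$ and $\partial_{x''}q^\vee=\partial_{x''}q$, and
likewise in the second factor. The first claim follows.

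Let $\mathcal W$ be the complex on $\A^{2m}\times\B^{2n-2m}$ obtained by
integrating $\LL(-(q^\vee+\xi'\cdot x'+\eta'\cdot y')/h)$ with compact support
over $(\xi',\eta')\in\B^{2m}$. By base change and the projection formula,
\[
I_0(\G^\vee,q^\vee)\simeq
R\Gamma_c(\A^{2m}\times\B^{2n-2m},\G\otimes\mathcal W)[2m].
\]
By Lemma~\ref{sec:osc}(ii), $\mathcal W$ vanishes where $|(x',y')|\geq1$, that
is, off $\B^{2n}$. Over $\B^{2n}$, the substitution $(\xi',\eta')\mapsto(a,b)$
is an automorphism of $\B^{2n}\times\B^{2m}$. So there \eqref{eq:square} gives
\[
\mathcal W\simeq\LL(-q/h)\otimes R\Gamma_c\big(\B^{2m},\LL(a\cdot b/h)\big).
\]
By Lemma~\ref{sec:osc}(i), the last factor is
$R\Gamma(\Delta,\Lambda)[-2m]=\Lambda[-2m]$.
\end{proof}

\subsection{}\label{sec:fourier}
We now finish the proof of Theorem~\ref{sec:valued} for finite $\Lambda$. We
may assume $\F$ perverse, so that $\F^\vee:=\FT_{J,h}\F$ is perverse too. Let
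$C$ be a component of $Y:=SS_h(\F)\cup r_J^{-1}SS_h(\F^\vee)$. Let $\mu$ be
the multiplicity of $C$ in $CC_h(\F)$, and $\mu^\vee$ that of $r_JC$ in
$CC_h(\F^\vee)$. Both are nonnegative rational numbers.

Choose a closed point of $C$ at which $Y$ is smooth. For $z=(a,b)\in\OO^{2n}$,
the functor $\tau_z\F:=\F(x-a)\otimes\LL(b\cdot x/h)$ translates $CC_h$ by
$\bar z$, and $\FT_{J,h}\tau_z\simeq\tau_{r_Jz}\FT_{J,h}$. So we may assume
the point is the origin. By Lemma~\ref{sec:linear}, applied to the tangent
space of $C$, we can choose $A$ as in \S\ref{sec:packets} so that
$\Gamma_{\bar q}$ meets $Y\times Y$ transversally at the origin. Then
\eqref{eq:milnor}, \eqref{eq:product} and Lemma~\ref{sec:packets} give
\[
\mu^2=\chi\big(I_0(\F\boxtimes\F,q)\big)
=\chi\big(I_0(\F^\vee\boxtimes\F^\vee,q^\vee)\big)=(\mu^\vee)^2.
\]
So $\mu=\mu^\vee$, and $\mu$ is an integer because its square is one. The
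equality of singular supports follows by
Proposition~\ref{sec:positive}.\qed

\subsection{}\label{sec:dilatation}
The Fourier dual of \eqref{eq:milnor} computes the fibers of the cycle without
any twisting. On a curve, nearby cycles on small discs of the following kind
were used by Abbes and Saito \cite{AS09} to study the refined Swan conductor.
\begin{proposition*}
Let $a\in\OO^n$, and suppose $SS_h(\F)\cap T^*_{\bar a}V$ is finite. Then
\[
\Psi\big(\F(a+hy)\big)\simeq\bigoplus_\xi E_\xi\otimes\LL(\xi\cdot y)[n],
\]
where $\xi$ runs over this finite set and $E_\xi$ is a constant complex. Its
Euler characteristic is the intersection number of $CC_h(\F)$ with
$T^*_{\bar a}V$ at $\xi$.
\end{proposition*}
\begin{proof}
Let $\N$ be the left side, and let $b\in\OO^n$. Integrate over $]\bar b[$
first, using Lemma~\ref{sec:osc}(i), and then use \S\ref{sec:tubes}. We find
\begin{align*}
I_{\bar b}(\FT_h\F,-a)
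&\simeq R\Gamma\big(\{|y|\leq1\},\F(a+hy)\otimes\LL(-b\cdot y)\big)[-n]\\
&\simeq R\Gamma\big(V_k,\N\otimes\LL(-\bar b\cdot y)\big)[-n].
\end{align*}
The last term is $i_{\bar b}^!\FT\N$, because the Fourier transform can also
be defined with $\mathrm{pr}_*$ \cite{KL}. Since
$\Gamma_{-\bar a}=r(T^*_{\bar a}V)$, Theorem~\ref{sec:valued}(iv) shows that
$\FT\N$ is supported on the given finite set, with the stated Euler
characteristics. Fourier inversion finishes the proof.
\end{proof}

\subsection{}\label{sec:rational}
For $\Lambda$ of characteristic zero we use the argument, suggested by
Beilinson, which proves \cite[Theorem 1.5(v)]{Ba}. By t-exactness we may
assume $\F$ perverse. It has a torsion-free perverse model $\F^\circ$ over the
integers of a finite extension of $\QQ_\ell$, and the reduction $\bar\F$ of
$\F^\circ$ modulo a uniformizer is perverse. The complex $\Psi_f(\F^\circ)$
has rationalization $\Psi_f(\F)$ and perverse reduction $\Psi_f(\bar\F)$. At a
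generic point of its support, its stalk is therefore a nonzero free module
placed in one degree. So $\Psi_f(\F)$ and $\Psi_f(\bar\F)$ have the same
support. Their stalks also have the same Euler characteristics.

Hence $SS_h(\F)=SS_h(\bar\F)$, and $CC_h(\bar\F)$ is a characteristic cycle
for $\F$. Twists and Fourier transforms commute with reduction and preserve
perversity. This proves Theorem~\ref{sec:valued} in general.

\section{Stationary phase}
We return to the setting of \S\ref{sec:weights}, and prove
Theorem~\ref{sec:main} and Corollary~\ref{sec:cor}.

\subsection{}
Part (i) of the theorem is a case of Theorem~\ref{sec:valued}. So is (iii),
since a linear change of variables gives
$\FT_{J,t}(\F_u)\simeq(\FT_J\F)_{u^J}$.

For (v), let $\theta>0$. The map $y\mapsto[t^\theta:y]$ defines a morphism
from a neighborhood of $x$ in $V_\OO$ to $\PP^n_k$, sending $x$ to $[x]$. So
the stalks $\Psi_f(\F_\theta)_x$ depend only on the stated restriction of
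$\F$. An isomorphism between the restrictions of two sheaves spreads to an
\'etale neighborhood of $[x]$. The stalks for the two sheaves then agree at
all points near $x$, and the two cycles agree there by \S\ref{sec:tests}. For
$\theta<0$, use instead $y\mapsto t^{-\theta}y$, which sends $V_k$ to the
origin.

For (ii) and (iv) we may assume $\F$ perverse. We may also assume $\Lambda$
finite. Indeed, with the notation of \S\ref{sec:rational}, one has
$SS(\F)=SS(\bar\F)$ by \cite[Theorem 1.5]{Ba} and $CC(\F)=CC(\bar\F)$ by
\cite{UYZ}.

\subsection{}
We prove (ii). The set $SS(\F)$ has pure dimension $n$ \cite{Be} and is the
support of $CC(\F)$ \cite[Proposition 5.14]{Sa}, so it suffices to compare
cycles. Let $f\in k[x]$ be such that $\Gamma_f$ meets $SS(\F)\cup SS^0(\F)$ in
a finite set, and let $x\in V(k)$. We may assume $f(x)=0$. Saito's Milnor
formula \cite[Theorem 5.9]{Sa} says that
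\[
(CC(\F),\Gamma_f)_x=-\dimtot\phi_f(\F)_x,
\]
where $\dimtot$ is dimension plus Swan conductor. By \S\ref{sec:tests}, it is
enough to show that $\chi(\Psi_f(\F_K)_x)$ has the same value.

The map $f$ is ULA relative to $\F$ off a finite set. Let $\N=\N_x$ be the
sheaf on $\A^1_{(0)}$ given by Proposition~\ref{sec:isolated}, and let $\eta$
be the geometric generic point. Then $\phi_f(\F)_x=\Cone(\N_0\to\N_\eta)$.
Base change to $\A^1_\OO$ and the projection formula for the lisse sheaf
$\LL(-y/t)$ give
\[
\Psi_f(\F_K)_x\simeq
R\Gamma\big((\A^1_\OO)_{(0)}\otimes_\OO K,\ \N\otimes\LL(-y/t)\big).
\]
Filter $\N$ by its generic part, extended by zero, and its closed stalk. The
closed stalk contributes $\chi(\N_0)$. For the extension by zero of a Galois
module $M$, the right side is Laumon's local Fourier transform
$\mathcal F^{(0,\infty')}(M)$ placed in degree one, and this has rank
$\dimtot M$ \cite[2.4.2 \& Th\'eor\`eme 2.4.3]{La}. (Laumon's coefficients are
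$\ell$-adic. The formula for the Euler characteristic follows for finite
coefficients, since a modular representation of a finite group lifts virtually
to characteristic zero.) The total is
$\chi(\N_0)-\dimtot\N_\eta=-\dimtot\phi_f(\F)_x$, as required.

\subsection{}
We prove (iv). Let $T=\GG_m^n\times\GG_m$ act on $T^*V$ by
\[
(\lambda,c)\cdot(x_i,\xi_i)=(\lambda_ix_i,\ c\lambda_i^{-1}\xi_i).
\]
Let $M$ be the character lattice of $T$. We regard $u$ as the real cocharacter
$(u,1)$, and write $t^u$ for the corresponding point of $T(K)$. Let $\kappa$
be an algebraic closure of the function field of $\Pol_k$, and
$f\in\kappa[x]$ the generic polynomial. On $V\times T_\kappa$ consider
\[
\G:=\F(\lambda^{-1}x)\otimes\LL(-f(x)/c).
\]
For a sheaf $\mathcal H$ with finite support, put
$z(\mathcal H):=\sum_x\chi(\mathcal H_x)[x]$. Let $\kappa'\supset\kappa$ be
algebraically closed, and let $\mu\in T(\kappa')$ be such that $\mu SS^u(\F)$
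meets $\Gamma_f$ in a finite set. Identify $\Gamma_f$ with $V$. After
rescaling $x$ and $f$, formula \eqref{eq:milnor} over $\kappa'((t^\RR))$ reads
\begin{equation}\label{eq:zero}
z\big(\Psi(\G_{\mu t^u})\big)=\big(\mu\,CC^u(\F)\big)\cdot\Gamma_f.
\end{equation}

\emph{The arrangement.} We use the compactness of the space of total group
orderings of $M$, as Sikora \cite{Si} does for universal Gr\"obner bases. An
ordering defines a valuation on $\Frac\kappa[M]$, which sends a Laurent
polynomial to its least exponent. The valuation ring is the filtered union of
the rings
\[
A_\alpha=\kappa[\sigma^\vee\cap M][1/e].
\]
Here $\sigma^\vee$ is a cone generated by finitely many positive elements
spanning $M_\QQ$, and $e$ has nonzero constant term. Apply
Lemma~\ref{sec:spreading} to $\G$, with $S$ the set of monomials in the
valuation ring. For each ordering we obtain a cone $\sigma$, dual to
$\sigma^\vee$, together with $e$, $R$ and $\widetilde\G$.

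The orderings for which the generators of $\sigma^\vee$ are positive form an
open set, and finitely many of these sets cover the space of orderings. Every
real cocharacter is nonnegative on the positive elements of some ordering, so
the corresponding cones $\sigma$ cover the space of real cocharacters. Take
the arrangement cut out on $\RR^n\times\{1\}$ by the hyperplanes spanned by
their facets. Each cell lies in the relative interior of a face of some
$\sigma$.

\emph{Constancy.} Fix one of the $\sigma$. For a face $\tau$, let $o_\tau$ be
the point of $\Spec\kappa[\sigma^\vee\cap M]$ where the monomials in
$\tau^\perp$ equal $1$ and all others vanish. If $u$ lies in the relative
interior of $\tau$, then $\mu t^u$ is an integral point of this toric variety,
with reduction $\mu o_\tau$. Since $e$ has nonzero constant term, we can fix
$\mu\in T(k)$ with $e(\mu o_\tau)\ne0$ for all faces $\tau$. As $f$ is generic
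over $k$, formula \eqref{eq:zero} applies. By Lemma~\ref{sec:spreading}, its
left side depends only on $\tau$. By \S\ref{sec:tests}, so does $CC^u(\F)$,
and hence its support.

\emph{Degeneration.} Let $u'$ be rational and let $u$ lie in the closure of
its cell. Then $u$ and $u'$ lie in the relative interiors of faces
$\tau\subset\tau'$ of one $\sigma$. Let $\kappa'=\kappa((s^\RR))$, with
valuation ring $\OO_1$. The point $\mu s^{u'}o_\tau$ is an $\OO_1$-point of
$\Spec A_\alpha$, with reduction $\mu o_{\tau'}$. Lift it to $R$, and pull
$\widetilde\G$ back to a ULA sheaf on $V_{\OO_1}$. By
Lemma~\ref{sec:spreading}, its generic and special fibers are
\[
\mathcal H=\Psi(\G_{\mu s^{u'}t^u})\quad\text{and}\quad
\mathcal H'=\Psi(\G_{\mu t^{u'}}).
\]
The polynomial $f$ is still generic over $k((s^\RR))$. So $\mathcal H$ has
finite support, and \eqref{eq:zero} applies to it. By \S\ref{sec:HS}(a),
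$\mathcal H'$ is the sheaf of nearby cycles of $\mathcal H$, so
$z(\mathcal H')$ is the specialization of $z(\mathcal H)$. Thus
\[
\big(\mu\,CC^{u'}(\F)\big)\cdot\Gamma_f
=\lim_{s\to0}\Big(\big(\mu s^{u'}CC^u(\F)\big)\cdot\Gamma_f\Big)
=\big(\mu\,\ini_{u'}CC^u(\F)\big)\cdot\Gamma_f.
\]
The last equality is the compatibility of intersection with specialization
\cite[\S20.3]{Ful}. It holds at the level of cycles because the limit is
effective and defined over $k$, hence meets $\Gamma_f$ properly. By
\S\ref{sec:tests} we conclude that $CC^{u'}(\F)=\ini_{u'}CC^u(\F)$. This
completes the proof of Theorem~\ref{sec:main}.\qed

\subsection{}
Finally we prove Corollary~\ref{sec:cor}. Write $Z^\theta=CC^\theta(\F)$.

(i) Let $m(\theta)$ be the multiplicity of $T_0^*V$ in $Z^\theta$, and
$\delta(\theta)$ the degree of $Z^\theta\cdot\Gamma_\xi$ for general $\xi$.
The generic rank of $\FT\F$ is $m(1)$, and the term of the formula indexed by
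a slope $\theta$ is $\delta(\theta)-m(\theta)$.

For rational $\theta<1$, homogeneity lets us replace $\rho_\lambda$ in
\eqref{eq:wall} by $(x,\xi)\mapsto(\lambda x,\xi)$. As $\lambda\to0$, all the
points over a general $\xi$ tend to $x=0$. As $\lambda\to\infty$, those with
$x\ne0$ escape. So $m(\theta+\varepsilon)=\delta(\theta)$ and
$m(\theta-\varepsilon)=m(\theta)$. At $\theta=1$ we may instead scale $\xi$
alone. The components of $Z^1$ other than $T_0^*V$ are conical in $x$, so
their images in the $\xi$-space have dimension less than $n$. The same then
holds for their limits, and $m(1-\varepsilon)=m(1)$. Adding the jumps of $m$
over $(0,1)$ to $m(\varepsilon)=\delta(0)$ gives the formula.

(ii) If there is no slope in $[0,1]$, then $Z^0=Z^1$. Conversely, suppose
$Z^0=Z^1$. This cycle is homogeneous in both $\xi$ and $x$, so neither $0$ nor
$1$ is a slope. A bihomogeneous cycle on $T^*V$ has a class in the
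$\GG_m^2$-equivariant Chow ring $\ZZ[\alpha,\beta]$, where $\alpha=[x_1=0]$
and $\beta=[\xi_1=0]$. If the cycle is effective and nonzero, its class is
nonzero with nonnegative coefficients \cite[\S8.5]{MS}.

Let $\theta\in(0,1)$ be a slope, and let $W$ be the closure in
$T^*V\times\PP^1$ of the family $\rho_\lambda Z^\theta$. Its direct image in
$T^*V$ is effective and bihomogeneous, and is nonzero since $Z^\theta$ is not
$\rho$-invariant. Let $Q_\theta$ be the class of this direct image. After an
isogeny, $\GG_m^2$ preserves $W$, acting on $\PP^1$ through the character
$(1-\theta)\alpha-\theta\beta$. Taking the divisor of $\lambda$ on $W$ and
using \eqref{eq:wall}, we get
\[
[Z^{\theta+\varepsilon}]-[Z^{\theta-\varepsilon}]
=\big((1-\theta)\alpha-\theta\beta\big)Q_\theta.
\]
The right side is positive when evaluated at $\alpha\gg\beta>0$. The sum of
the left sides over all slopes in $(0,1)$ is $[Z^1]-[Z^0]=0$. So there are no
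such slopes.

(iii) Put $\theta=1/d$ and $\G=\F\otimes\LL(-P)$. The polynomial
$tP(t^{-\theta}x)$ lies in $\OO[x]$ and reduces to $P_d$. By
Theorem~\ref{sec:valued}(iii), $SS_t(\G_\theta)$ meets the zero section at
most at the origin. Formula \eqref{eq:milnor} with $f=0$ gives
\[
N:=\chi\big(\Psi(\G_\theta)_0\big)=(Z^\theta,\Gamma_{P_d})_0.
\]
The automorphism $t\mapsto t^\theta$ of $K$ identifies $CC^1(\G)$ with
$CC_h(\G_\theta)$, where $h=t^\theta$. For $\xi\in\OO'^n$ we have
$\xi/h=(t^{1-\theta}\xi)/t$, and $t^{1-\theta}\xi$ reduces to zero. So all the
nearby cycles in the definition of $SS_h(\G_\theta)$ are supported at the
origin, and $SS_h(\G_\theta)\subset T_0^*V$. By \eqref{eq:milnor} with $f=0$,
now at scale $h$, we find $CC^1(\G)=N[T^*_0V]$.

By Theorem~\ref{sec:main}, $SS(\FT\G)$ lies in the zero section, which has
multiplicity $N$ in $CC(\FT\G)$. So the perverse sheaf $\FT\G$ is a local
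system of rank $N$ placed in degree $-n$ (\cite[Lemma 2.1]{Be},
\cite[\S4]{Ba}). Its stalk at the origin is $R\Gamma_c(V,\G)[n]$, which gives
the vanishing and the dimension.

Suppose $p\nmid d$. For $x\ne0$ the linear map $P_d\mapsto dP_d(x)$ is then
surjective. So the pairs $(x,P_d)$ with $x\ne0$ and
$(x,dP_d(x))\in SS^\theta(\F)$ form a set whose dimension is at most that of
the space of forms. Its fibers over that space are stable under scaling $x$,
hence empty or of positive dimension. The general fiber is therefore
empty.\qed

\end{document}
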